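\documentclass[a4paper, 10pt]{article}
\usepackage[a4paper, total={6in, 9.5in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,tikz-cd,float,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\RG}{R\Gamma}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
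\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ext}{{\textstyle\bigwedge}}

\begin{document}

\title{On modulo $\ell$ cohomology of $\Bun_G$:\\ an Atiyah--Bott formula for the Fargues--Fontaine curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Atiyah and Bott showed that the rational cohomology of the moduli of $G$-bundles on a Riemann surface is freely generated by the K\"unneth components of characteristic classes. The local Langlands program is now formulated on the stack $\Bun_G$ of $G$-bundles on the Fargues--Fontaine curve, where the corresponding question is about coefficients of characteristic $\ell\neq p$. We answer it for unramified $G$, using the Lang map of the loop group which underlies $p$-adic Deligne--Lusztig theory. For simply connected $G$ and every $\ell\neq p$, the cochain algebra of $\Bun_G$ is the algebra of coinvariants of the Weil group on the cochains of $BG$. Outside a few small primes, and at all $\ell \neq p$ for $GL_n$, we obtain a closed formula for the Betti numbers of every component. As an application, we compute the modular cohomology of a split simply connected simple $p$-adic group in all degrees up to twice its rank.
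\end{abstract}

\section{Introduction}

\subsection{Context and history}

Two classical theories for a finite group of Lie type $G(\F_q)$ start from the Lang map $g\mapsto g^{-1}\sigma(g)$. Deligne and Lusztig \cite{DL76} used it to construct representations. Quillen \cite{Qui72} and Friedlander \cite{Fri82} computed cohomology modulo $\ell$ by viewing $BG(\F_q)$ as the space of Frobenius fixed points on $BG$; see \cite{GrL20} for a recent account.

Over a non-archimedean local field $K$, the Lang map lives on the loop group $LG$. The first theory then leads to $p$-adic Deligne--Lusztig spaces \cite{Iva23, CI23}. Their cohomology modulo $\ell$ was studied by L\"owit \cite{Low24}, who found in it a part of the modular local Langlands correspondence for $GL_n$. He asks what can be said for other groups and on the derived level, and he suggests that the explicit geometry of loop groups could help to understand the construction of Fargues and Scholze \cite{FS21}. We follow this suggestion by developing the $p$-adic counterpart of the second theory.

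The Lang map of $LG$ is not surjective. The quotient $LG/_\sigma LG$ by $\sigma$-conjugation is therefore larger than $BG(K)$: it is the Kottwitz stack, with one stratum for each $\sigma$-conjugacy class. The stack $\Bun_G$ of \cite{FS21} has strata indexed by the same set, glued in the opposite order. The two stacks were compared geometrically in \cite{GIZ23}, and their categories of torsion sheaves in \cite{GHILZ26}.

To our knowledge, the cohomology ring of $\Bun_G$ has not been computed in the literature. For a projective curve, the analogous ring is described by the formula of Atiyah and Bott \cite{AB83}, extended to all characteristics by Heinloth and Schmitt \cite{HS10} and refined to a product formula by Gaitsgory and Lurie \cite{GL19}. In our setting the Harder--Narasimhan stratification does not give the answer. Its strata contribute twisted modular cohomology groups of $p$-adic groups, which are themselves hard to compute, and these contributions partly cancel (Example \ref{example: SL2}).

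\subsection{Approach and results}

Let $G$ be an unramified connected reductive group over $K$. Let $\F_q$ be the residue field of $K$, of characteristic $p$, and put $\Lambda=\overline{\F}_\ell$ with $\ell\neq p$. For a stack $Y$ we regard $\RG(Y)=\RG(Y,\Lambda)$ as an $E_\infty$-algebra. The argument follows Figure \ref{diagram}, in which the square is cartesian and the dotted arrows stand for identifications of cochain algebras.

\begin{figure}[H]
\centering
\begin{tikzcd}
\Bun_G \arrow[dotted]{r} & LG/_\sigma LG \arrow{r} \arrow{d} & BLG \arrow{d}{(\id,\id)} \arrow[dotted]{r} & \Map(S^1, BG(\CC)) \\
& BLG \arrow{r}{(\id,\sigma)} & BLG\times BLG &
\end{tikzcd}
\caption{The Lang square of the loop group.}\label{diagram}
\end{figure}

The circle on the right accounts for tame inertia, and the square accounts for Frobenius. Let $\Gamma\cong\Z[1/p]\rtimes\Z$ be the dense subgroup of the tame Weil group generated by a Frobenius element and a generator of tame inertia. It acts on $\RG(BG_{K^s})$. Our first result is an analogue of the product formula, and it holds at the torsion primes of $G$ as well.

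\begin{theorem}[Theorem \ref{theorem: product formula}]\label{intro: product}
Let $G$ be semisimple and simply connected. For every $\ell\neq p$ there is an isomorphism
$$\RG(\Bun_G)\cong\colim_{B\Gamma}\ \RG(BG_{K^s}),$$
where the colimit is formed in $E_\infty$-algebras over $\Lambda$.
\end{theorem}

To evaluate this colimit we impose the conditions on $\ell$ listed in Setup \ref{setup}. They hold for every $\ell\neq p$ if $G=GL_n$. If $G$ is split and simply connected, they hold for $\ell>5$, and for odd $\ell$ in classical types. Under these conditions $H^\bullet(BG_{K^s})=\Lambda[x_1,\dots,x_r]$, where $x_i$ has degree $2d_i$, the $d_i$ are the degrees of the Weyl group, and geometric Frobenius multiplies $x_i$ by $\varepsilon_iq^{d_i}$. The roots of unity $\varepsilon_i$ equal $1$ for split $G$. Put
\begin{equation}\label{equation: I and J}
I=\{i\mid \varepsilon_iq^{d_i}=1\text{ in }\Lambda\},\qquad J=\{j\mid \varepsilon_jq^{d_j-1}=1\text{ in }\Lambda\}.
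\end{equation}

\begin{theorem}[Theorem \ref{theorem: main}]\label{intro: main}
Let $G$ be unramified and let $\ell$ be as in Setup \ref{setup}. The cohomology of every connected component of $\Bun_G$ has Poincar\'e series
\begin{equation}\label{equation: series}
\prod_{i\in I}\frac{1+t^{2d_i-1}}{1-t^{2d_i}}\ \cdot\ \prod_{j\in J}\bigl(1+t^{2d_j-1}\bigr)\ \cdot\prod_{j\in J,\ d_j>1}\frac{1}{1-t^{2d_j-2}}.
\end{equation}
\end{theorem}

For simply connected $G$ we also describe the ring, up to a filtration, as a tensor product of polynomial, exterior and divided power algebras. To see the analogy with Atiyah--Bott, let $V$ be the span of the $x_i$, a representation of the Weil group $\cW_K$. The groups $H_0$, $H_1$, $H_2$ of $\cW_K$ with coefficients in $V$ have bases indexed by $I$, $I\sqcup J$, $J$ respectively. So there is one generator for each K\"unneth component of positive degree, with $\cW_K$ in the role of the surface.

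The two dotted arrows are preparatory. The left one is in the spirit of \cite{GIZ23, GHILZ26}; we need it only for constant coefficients, and we deduce it directly from a theorem of \cite{GIZ23}. The right one is a form of Quillen's description of the affine Grassmannian as a loop space \cite{Mit88}. The remaining difficulty in Theorem \ref{intro: main} is that divided powers could support differentials in the Eilenberg--Moore spectral sequence of the square. They are in general not detected on tori of $G$. We show that they become so after an unramified Weil restriction.

\subsection{Consequences and further questions}

The classifying stack of $G(K)$ is open in $\Bun_G$, and its complement has large codimension. This gives information on the groups $H^i(G(K),\Lambda)=\Ext^i(\Lambda,\Lambda)$, formed in smooth representations.

\begin{corollary}[Corollary \ref{corollary: group cohomology}]\label{intro: corollary}
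Let $G$ be split, almost simple and simply connected of rank $r$. Then $H^i(\Bun_G)\cong H^i(G(K),\Lambda)$ for $i\leq 2r$. For $\ell$ as in Setup \ref{setup}, the dimension of this group is the coefficient of $t^i$ in \eqref{equation: series}.
\end{corollary}

For $i=2$ the dimension is $1$ if $\ell\mid q-1$ and $0$ otherwise, in agreement with Moore's description of central extensions \cite{Moo68}. For a higher example, suppose that $q$ has order $7$ modulo $\ell$. In the range $0<i\leq16$, the group $H^i(E_8(K),\Lambda)$ is then one-dimensional for $i=14,15$ and zero otherwise.

The set $J$ has no counterpart for finite groups, and it can be nonempty at banal primes. If $q$ has order $3$ modulo $\ell$, then $\ell$ is banal for $Sp_4(K)$, yet $\Bun_{Sp_4}$ has cohomology in infinitely many degrees (Example \ref{example: Sp4}).

We do not treat ramified groups, and we do not resolve the multiplicative extensions in the filtration. At torsion primes, Theorem \ref{intro: product} turns the computation of Betti numbers into a problem in topology, which we leave open. We also do not compute the complexes attached to individual Deligne--Lusztig spaces in \cite{Low24}. It would be interesting to know how the classes found here act on them.

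\subsection{Structure of the article}

In \S\ref{section: cochains} we collect what we need about cochain algebras. The left dotted arrow of Figure \ref{diagram} is constructed in \S\ref{section: comparison} and the right one in \S\ref{section: loop}. In \S\ref{section: main} we take Frobenius fixed points and prove the results stated above.

\subsection{Notation}

The field $K$ may have either characteristic, and $\varpi$ is a uniformizer. We write $k=\overline{\F}_q$. For a perfect $k$-algebra $A$, the ring of $\cO_K$-Witt vectors is $\WW(A)$ and its Frobenius is $\sigma$. Put $\breve\cO=\WW(k)$ and $\breve K=\breve\cO[1/\varpi]$, and let $K^s$ be a separable closure of $\breve K$.

We fix a reductive $\cO_K$-model of $G$ and a maximal torus $T$ of a Borel subgroup, with absolute Weyl group $W$. The loop groups are $LG(A)=G(\WW(A)[1/\varpi])$ and $L^+G(A)=G(\WW(A))$, and $L^{++}G(A)$ is the kernel of $L^+G(A)\to G(A)$. The affine Grassmannian $\Gr=LG/L^+G$ is an increasing union of perfections of projective varieties \cite{Zhu17, BS17}. The stack $\Bun_G$ is taken over $k$. We abbreviate ``perfectly of finite presentation'' to pfp. We write $\ext[y]$ for an exterior algebra and $\Lambda\langle\eta\rangle$ for a divided power algebra.

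\section{Algebras of cochains}\label{section: cochains}

\subsection{Conventions}

We use two kinds of test objects: spectra of perfect $k$-algebras, and affinoid perfectoid spaces $S=\Spa(R,R^+)$ over $k$, with the usual cardinality bounds \cite{Sch17}. A \emph{prestack} is a presheaf of groupoids on test objects of one kind. We put
$$\RG(Y)=\lim_{U\to Y}\RG(U_{\text{\'et}},\Lambda),$$
where $U$ runs through test objects, and we write $H^i(Y)$ for its cohomology. For a ring $B$ we write $\RG(B)=\RG(\Spec B_{\text{\'et}},\Lambda)$.

The functor $\RG$ takes colimits to limits. It is unchanged by \'etale sheafification, and on the perfectoid side by v-sheafification. It satisfies descent for h-hypercovers of pfp schemes and for v-hypercovers of v-sheaves. Quotients $Y/H$ and classifying stacks $BH$ are formed in prestacks, except for coset spaces of loop groups, which are \'etale sheaves. For an endomorphism $s$ of $H$, the quotient of $H$ by the action $h\cdot g=hgs(h)^{-1}$ is denoted $H/_sH$. Tensor products of $E_\infty$-algebras are derived.

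Let $\mathbb{I}$ be the perfect affine line on the schematic side, and the disc $S\mapsto R^+$ on the perfectoid side. A pointed presheaf $N$ is \emph{contractible} if some map $\mathbb{I}\times N\to N$ is the identity over $1$ and the base point over $0$.

\begin{lemma}\label{lemma: contractible}
Let $Y'\to Y$ be a map whose base change to every test object $U\to Y$ is isomorphic to $U\times N$ with $N$ contractible. Then $\RG(Y)\cong\RG(Y')$.
\end{lemma}
\begin{proof}
Since $\ell\neq p$, we have $\RG(X)\cong\RG(X\times\mathbb{I})$ for test objects $X$, hence for all prestacks. So homotopic maps agree on cohomology, and $\RG(U)\cong\RG(U\times N)$. Now take the limit over $U$.
\end{proof}

\subsection{Generic fibers}

We use three known facts.
\begin{itemize}
\item[(a)] For a henselian pair $(B,\mathfrak b)$ we have $\RG(B)\cong\RG(B/\mathfrak b)$ \cite{Gab94}.
\item[(b)] If $B$ is henselian along $t$, with $t$-adic completion $\widehat B$, then $\RG(B[1/t])\cong\RG(\widehat B[1/t])$ \cite[Theorem 6.11]{BM21}.
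\item[(c)] For an affinoid perfectoid space, $\RG(\Spa(R,R^+))\cong\RG(R)$, and the map $\RG(R^+)\to\RG(R)$ is unchanged by tilting \cite[\S3.2]{Hub96}, \cite[Theorem 2.2.7]{CS24}.
\end{itemize}

\begin{lemma}\label{lemma: generic fibers}
Let $A$ be a perfect $k$-algebra.
\begin{itemize}
\item[(1)] Let $C/k$ be a complete algebraically closed non-archimedean field with pseudo-uniformizer $t$. Then $\RG(A)\cong\RG\bigl((A\widehat\otimes_k\cO_C)[1/t]\bigr)$.
\item[(2)] Pullback from $\WW(A)$ and from $\breve K$ gives $\RG(A)\otimes\RG(\breve K)\cong\RG(\WW(A)[1/\varpi])$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Let $B$ be the henselization of $A\otimes_k\cO_C$ along $t$, and let $j$ be the inclusion of $\Spec B[1/t]$ in $\Spec B$. Then $Rj_*\Lambda=\Lambda$. This is clear for $A=k$, and direct images commute with base change along $k\to A$, by \cite[Th.\ finitude, 1.9]{Del77} and a limit argument. By (b) and (a), the right-hand side is therefore $\RG(B)=\RG(A\otimes_kk')$, where $k'$ is the residue field of $C$. This equals $\RG(A)$, since $k'/k$ is an extension of algebraically closed fields.

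(2) The ring $\WW(A)\otimes_{\breve\cO}\cO_{K^s}$ is henselian along $\varpi$. Its completion is perfectoid with tilt $A\widehat\otimes_k\cO_C$, where $C$ is the tilt of the completion of $K^s$. By (a), (b), (c) and (1), the map $\RG(A)\cong\RG(\WW(A))\to\RG(\WW(A)\otimes_{\breve\cO}K^s)$ is an isomorphism. It is equivariant for the Galois group of $\breve K$, which acts trivially on the source. Take Galois cohomology.
\end{proof}

\subsection{Eilenberg--Moore arguments}

In the rest of this section prestacks are schematic.

\begin{definition}
A prestack $Y$ is \emph{cohomologically finite} if each $H^i(Y)$ is finite-dimensional and $\RG(Y)\otimes\RG(U)\cong\RG(Y\times U)$ for all test objects $U$.
\end{definition}

The K\"unneth formula then holds with any prestack in place of $U$, by passing to the limit. Pfp schemes are cohomologically finite \cite[Th.\ finitude]{Del77}. So is an increasing union of pfp schemes whose cohomology stabilizes in each degree. If a group $H$ is cohomologically finite, then so is $BH$, since each cohomology group of $BH\times U$ involves only finitely many $H^n\times U$.

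\begin{lemma}\label{lemma: EM}
Let a connected group ind-scheme $H$ act on a cohomologically finite $Y$. For every map of prestacks $X\to BH$ we have
$$\RG(Y/H)\otimes_{\RG(BH)}\RG(X)\cong\RG(Y/H\times_{BH}X).$$
\end{lemma}
\begin{proof}
By the K\"unneth formula, the direct images of $\Lambda$ along the base changes of $Y/H\to BH$ to test objects are compatible with pullback. They define a complex $\cF$ on $BH$, and we must prove that
$$\RG(BH,\cF)\otimes_{\RG(BH)}\RG(X)\to\RG(X,\cF)$$
is an isomorphism. The cohomology sheaves of $\cF$ are given by actions of $H$ on the discrete spaces $H^i(Y)$. These actions are trivial because $H$ is connected. So the claim holds for each $\tau_{\leq n}\cF$ by d\'evissage. For $\tau_{>n}\cF$ both sides lie in degrees $>n$; on the left this follows from the normalized bar complex, as $H^0(BH)=\Lambda$. Let $n\to\infty$.
\end{proof}

\begin{lemma}\label{lemma: Zeeman}
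Let $f:\cA\to\cA'$ be a map of augmented $E_\infty$-algebras whose augmentation ideals have cohomology in degrees $\geq2$. If $\Lambda\otimes_\cA\Lambda\to\Lambda\otimes_{\cA'}\Lambda$ is an isomorphism, then so is $f$.
\end{lemma}
\begin{proof}
Suppose that the cone $Q$ of $f$ has its lowest cohomology in degree $n$. The cone of the map of bar constructions has an increasing filtration by word length. Its first step is $Q[1]$, and all later graded pieces lie in degrees $\geq n$. So it has nonzero cohomology in degree $n-1$.
\end{proof}

\subsection{Coinvariants of an endomorphism}\label{subsection: coinvariants}

\begin{notation}
Let $s$ be an endomorphism of an $E_\infty$-algebra $\cA$. The coequalizer of $\id$ and $s$ is
$$\cA_s=\cA\otimes_{\cA\otimes\cA}\cA,$$
where the two maps $\cA\otimes\cA\to\cA$ are $(\id,\id)$ and $(\id,s)$. For a graded-commutative algebra $A$ with an endomorphism $s$, we likewise put $E(A,s)=\Tor^{A\otimes A}(A,A)$.
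\end{notation}

The bar filtration of $\cA_s$ is increasing, exhaustive and bounded below. It gives a functorial and multiplicative \emph{bar spectral sequence}
$$E(H^\bullet\cA,s)\Longrightarrow H^\bullet(\cA_s),$$
whose differentials lower the $\Tor$-degree by at least $2$. We will use two formal observations about an equivariant map $\cA\to\cA'$.
\begin{itemize}
\item If it is injective on $E$ and the spectral sequence of $\cA'$ degenerates, then that of $\cA$ degenerates.
\item If it is surjective on $E$ and the spectral sequence of $\cA$ degenerates, then that of $\cA'$ degenerates, and $H^\bullet(\cA_s)\to H^\bullet(\cA'_s)$ is surjective.
\end{itemize}

\begin{lemma}\label{lemma: Lang square}
Let $H$ be a connected, cohomologically finite group ind-scheme with an endomorphism $s$. Then $\RG(BH)_s\cong\RG(H/_sH)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lemma: EM} to the two-sided action of $H\times H$ on $H$, whose quotient is $BH$, and to the map $(\id,s):BH\to B(H\times H)$.
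\end{proof}

\begin{lemma}\label{lemma: Tor}
Let $A=\Lambda[x_1,\dots,x_a]\otimes\ext[y_1,\dots,y_b]$, with $x_i$ of even and $y_j$ of odd degree. Assume that all generators are eigenvectors of $s$. Then
$$E(A,s)=\bigotimes_{sx_i=x_i}\bigl(\Lambda[x_i]\otimes\ext[\xi_i]\bigr)\otimes\bigotimes_{sy_j=y_j}\bigl(\ext[y_j]\otimes\Lambda\langle\eta_j\rangle\bigr).$$
Here $\xi_i$ and $\eta_j$ have $\Tor$-degree $1$, and total degrees $\deg x_i-1$ and $\deg y_j-1$.
\end{lemma}
\begin{proof}
It suffices to treat one generator, with eigenvalue $c$. The Koszul resolution gives the complex $\Lambda[x]\otimes\ext[\xi]$ with $\xi\mapsto(1-c)x$. The Tate resolution gives $\ext[y]\otimes\Lambda\langle\eta\rangle$ with $\eta^{[n]}\mapsto(1-c)y\eta^{[n-1]}$. In both cases the differential vanishes if $c=1$, and the homology is $\Lambda$ otherwise.
\end{proof}

\section{From \texorpdfstring{$\Bun_G$}{Bun G} to the loop group}\label{section: comparison}

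In this section we identify the cochains of $\Bun_G$ and of $LG/_\sigma LG$. Fix $C$ and $t$ as in Lemma \ref{lemma: generic fibers}. Base change to $C$ does not affect cohomology \cite[Theorem 19.5]{Sch17}. So all perfectoid test objects $S=\Spa(R,R^+)$ will lie over $\Spa(C,\cO_C)$, and $R$ carries its spectral norm.

\subsection{Reduction modulo topologically nilpotent elements}

Put $\overline R=R^\circ/R^{\circ\circ}$. For a schematic prestack $Y$, define a perfectoid prestack by $\overline Y(S)=Y(\overline R)$. The pair $(R^\circ,R^{\circ\circ})$ is henselian. The maps $\RG(\overline R)\cong\RG(R^\circ)\to\RG(S)$ therefore give a natural map of $E_\infty$-algebras
\begin{equation}\label{equation: reduction}
\RG(Y)\to\RG(\overline Y).
\end{equation}

\begin{lemma}\label{lemma: reduction}
The map \eqref{equation: reduction} is an isomorphism if $Y$ is a separated pfp scheme, and also if $Y=LG/_\sigma LG$.
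\end{lemma}
\begin{proof}
First let $Y=\Spec A$ be the perfection of an affine scheme \'etale over $\mathbb A^n$. The presheaf $Y^\circ:S\mapsto Y(R^\circ)$ is represented by an affinoid perfectoid space with ring of functions $(A\widehat\otimes_k\cO_C)[1/t]$. So the composite $\RG(Y)\to\RG(\overline Y)\to\RG(Y^\circ)$ is an isomorphism by Lemma \ref{lemma: generic fibers}. By Hensel's lemma, lifting a point from $\overline R$ to $R^\circ$ amounts to lifting its $n$ coordinates. The fibers of $Y^\circ\to\overline Y$ are thus copies of the contractible presheaf $S\mapsto(R^{\circ\circ})^n$, and Lemma \ref{lemma: contractible} finishes this case.

By de Jong's theorem on alterations, every separated pfp scheme has an h-hypercover by finite disjoint unions of such $Y$. The functor $Y\mapsto\overline Y$ preserves finite limits, and after sheafification it preserves finite disjoint unions. So it remains to see that it takes h-covers to v-surjections.

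Every $S$ has a v-cover by a product of points, for which $R^\circ=\prod_i\cO_{C_i}$ with $C_i$ algebraically closed. The connected components of $\Spec R^\circ$ are then spectra of ultraproducts of the $\cO_{C_i}$ \cite[proof of Lemma 6.2]{BS17}. Those of $\Spec\overline R$ are reduced closed subschemes of these. So they are again spectra of valuation rings with algebraically closed fraction field. An h-cover has a section over such a ring, and the section extends to a clopen neighbourhood of the component. Hence every h-cover has a section over $\Spec\overline R$, as required.

Next consider $LG\to LG/L^{++}G$. The target is a torsor over $\Gr$ under the perfection of $G_k$, so it is an increasing union of separated pfp schemes. The map is surjective on $A$-points, because a $G$-torsor over $\WW(A)$ trivialized modulo $\varpi$ is trivial. \'Etale coordinates at the identity identify $L^{++}G(A)$ with $(\varpi\WW(A))^{\dim G}$. Thus $L^{++}G$ and $\overline{L^{++}G}$ are contractible, through multiplication by Teichm\"uller elements. By Lemma \ref{lemma: contractible}, \eqref{equation: reduction} is an isomorphism for all powers of $LG$. Finally, $LG/_\sigma LG$ is a colimit of such powers.
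\end{proof}

\subsection{Germs of moderate growth}

Recall that the Fargues--Fontaine curve is $X_S=Y_S/\sigma^{\Z}$. For $0<\rho<1$, the ring $\WW(R^\circ)[1/\varpi[t]]$ carries the Gauss norm
$$\Bigl|\sum_n[a_n]\varpi^n\Bigr|_\rho=\sup_n|a_n|\rho^n.$$
Completing for the norms in an interval gives the functions on the corresponding annulus of $Y_S$. We have $|\sigma x|_{\rho^q}=|x|_\rho^q$, and $\log|x|_\rho$ is a convex function of $\log\rho$. See \cite[Chapter 1]{FF18} and \cite[\S5]{KL15}.

\begin{definition}
Let $\cR=\cR(S)$ be the colimit for $\rho\to1$ of the rings of functions on the annuli $Y_{S,[\rho,1)}$. Put
$$\cM^+=\{x\in\cR\mid |x|_\rho\leq1\text{ for all $\rho$ close to }1\},\qquad\cM=\cM^+[1/\varpi],\qquad\cJ=\bigcap_n\varpi^n\cM^+.$$
\end{definition}

Thus $\cM$ consists of the germs with $|x|_\rho\leq\rho^{-N}$ for some $N$. It contains $\WW(R^\circ)[1/\varpi]$, and $\cJ$ is an ideal of it. The next two lemmas are variants of properties of the ring $B^+$ of \cite{FF18}; compare also \cite[Proposition 2.1.3]{PR21}.

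\begin{lemma}\label{lemma: henselian}
The pair $(\cM,\cJ)$ is henselian, and there is a natural $\sigma$-equivariant isomorphism $\cM/\cJ\cong\WW(\overline R)[1/\varpi]$.
\end{lemma}
\begin{proof}
Let $\cM^+_\rho$ be the ring of functions on $Y_{S,[\rho,1)}$ with $|x|_u\leq1$ for all $u\in[\rho,1)$. It is $\varpi$-adically complete, so the colimit $\cM^+$ is henselian along $\varpi$, hence along $\cJ$. Being henselian depends only on the non-unital ring $\cJ$, which gives the first claim.

We show that $R^\circ\to\cM^+/\varpi$, $a\mapsto[a]$, is surjective. Let $x\in\cM^+_\rho$ and $\delta\in[\rho^{1/4},1)$. Choose $y=\sum[a_n]\varpi^n$ with $|x-y|_u\leq\rho$ for $u\in[\rho,\delta]$. Then $|a_n|\rho^n\leq1$ and $|a_n|\delta^n\leq1$ for all $n$. So $a(\delta):=a_0$ lies in $R^\circ$, and
\begin{equation}\label{equation: estimate}
|x-[a(\delta)]|_u\leq\max(\rho/u,\ u/\delta)\qquad\text{for }u\in[\rho,\delta].
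\end{equation}
Put $a=a(\rho^{1/4})$. Taking $u=\rho^{1/2}$ gives $|[a(\delta)]-[a]|_{\rho^{1/2}}\leq\rho^{1/4}$. Now $[a(\delta)]-[a]$ lies in $[a(\delta)-a]+\varpi\WW(R^\circ)$. It follows that $|a(\delta)-a|\leq\rho^{1/4}$, and then that $|[a(\delta)]-[a]|_u\leq u$ for $u\geq\rho^{1/4}$. For such $u$, \eqref{equation: estimate} yields $|x-[a]|_u\leq u/\delta$ whenever $\delta\geq u$. Letting $\delta\to1$, we find $x-[a]\in\varpi\cM^+$.

We have $[a]\in\varpi\cM^+$ if and only if $|a|<1$. So $\cM^+/\varpi=\overline R$. Since $\cM^+$ is $\varpi$-torsion free and $\overline R$ is perfect, the $\varpi$-adic completion of $\cM^+$ is $\WW(\overline R)$. The map from $\cM^+$ to its completion has kernel $\cJ$, and it is surjective already on $\WW(R^\circ)$.
\end{proof}

\begin{lemma}\label{lemma: growth}
Let $x\in\cR^n$ satisfy $\sigma(x)=ax$ for a matrix $a$ over $\cM$. Then $x\in\cM^n$.
\end{lemma}
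\begin{proof}
Use the maximum norm on vectors and put $f(v)=\max(0,\log|x|_{e^{-v}})$. This is a continuous convex function on some interval $(0,v_0]$. After shrinking $v_0$, the equation gives $qf(v/q)\leq f(v)+Nv$ for some $N\geq0$. Let $M_m$ be the maximum of $f$ on $[q^{-m-1}v_0,q^{-m}v_0]$. Then $q^{m+1}M_{m+1}\leq q^mM_m+Nv_0$, so $f(v)\to0$ as $v\to0$. By convexity, $f(v)\leq vf(v_0)/v_0$. This is the required bound.
\end{proof}

\subsection{The comparison}

Put $\cG(S)=G(\cM(S))$. For $g\in\cG(S)$, the trivial $G$-bundle on an annulus $Y_{S,[\rho,1)}$ with Frobenius $g\sigma$ descends to a $G$-bundle $\cE_g$ on $X_S$.

\begin{theorem}[Gleason--Ivanov--Zillinger]\label{theorem: GIZ}
Every $G$-bundle on $X_S$ is, v-locally on $S$, isomorphic to $\cE_g$ for some $g\in G(\WW(R^\circ)[1/\varpi])$.
\end{theorem}
\begin{proof}
The charts of \cite[Theorem V.3.7]{FS21} cover $\Bun_G$. They factor through the stack of meromorphic bundles by \cite[Theorem 1.1]{GIZ23}. By \cite[Theorem 1.4]{GIZ23}, that stack is the v-sheafification of the functor of $R^\circ$-points of the Kottwitz stack.
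\end{proof}

\begin{proposition}\label{proposition: comparison}
There is an isomorphism of $E_\infty$-algebras $\RG(\Bun_G)\cong\RG(LG/_\sigma LG)$.
\end{proposition}
\begin{proof}
An isomorphism $\cE_g\to\cE_{g'}$ is an element $h\in G(\cR)$ with $\sigma(h)=g'^{-1}hg$. Choose a closed embedding $G\subseteq SL_n$. This equation is linear in the matrix entries of $h$, with coefficients in $\cM$. So $h\in G(\cM)$ by Lemma \ref{lemma: growth}. Hence $\cG/_\sigma\cG\to\Bun_G\times\Spa C$ is fully faithful. By Theorem \ref{theorem: GIZ}, it becomes an isomorphism after v-sheafification.

By Lemma \ref{lemma: henselian} and the smoothness of $G$, we have a $\sigma$-equivariant surjection of presheaves of groups $\cG\to\overline{LG}$. \'Etale coordinates at the identity identify its kernel with $\cJ^{\dim G}$. This presheaf is contractible, through multiplication by $[z]$ for $z\in R^+$. Applying Lemma \ref{lemma: contractible} to all powers of the surjection, and then Lemma \ref{lemma: reduction}, we get
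\[
\RG(\Bun_G)\cong\RG(\cG/_\sigma\cG)\cong\RG(\overline{LG}/_\sigma\overline{LG})\cong\RG(LG/_\sigma LG).\qedhere
\]
\end{proof}

\section{The classifying stack of the loop group}\label{section: loop}

In this section we assume that $G_\der$ is simply connected. Put $Z=G/G_\der$ and $\pi=X_*(Z)$. For $H=G,T$, let $L^0H\subseteq LH$ be the preimage of $L^+Z$. Then $LG/L^0G=\pi$.

The quotient $\Gr^0=L^0G/L^+G$ is the affine Grassmannian of $G_\der$. Its Iwahori orbits are perfect affine spaces. They are indexed by the coroot lattice, and they have the same dimensions as for the complex group \cite[\S1.4]{Zhu17}. There are finitely many of each dimension, so $\Gr^0$ is connected and cohomologically finite. The same then holds for the $G_k$-torsor $L^0G/L^{++}G$ over it, and for $L^0G$ by Lemma \ref{lemma: contractible}.

\subsection{Characteristic classes}

For a split reductive group $H$ over $\breve\cO$, put $\cB_H=\RG(BH_{\breve\cO})$ and $P_H=H^\bullet(\cB_H)$. The cohomology of split reductive groups commutes with base change. So $\cB_H$ agrees, functorially in $H$, with the cochains of $BH_{K^s}$, of $BH_k$, and of the space $BH(\CC)$ \cite[\S8]{Fri82}. It also agrees with $\RG(BL^+H)$ by Lemma \ref{lemma: contractible}.

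\begin{construction}\label{construction}
A generator of tame inertia identifies $\RG(\breve K)$ with the cochains of $S^1$. An $A$-point of $BLH$ gives a map $\Spec\WW(A)[1/\varpi]\to BH_{\breve\cO}$. Pulling back, applying Lemma \ref{lemma: generic fibers}(2) and taking the limit over $A$, we obtain
\begin{equation}\label{equation: evaluation}
\cB_H\to\RG(BLH)\otimes\RG(\breve K)\cong\RG(BLH)^{S^1}.
\end{equation}
Let $\cD_H=\cB_H\otimes S^1=(\cB_H)_{\id}$ be the colimit of the constant diagram $\cB_H$ over $S^1$. By adjunction, \eqref{equation: evaluation} corresponds to a map
$$e_H:\cD_H\to\RG(BLH).$$
It is functorial in $H$. Over $BL^+H$ the torsors extend to $\WW(A)$, so the composite $\cD_H\to\RG(BL^+H)=\cB_H$ is induced by collapsing $S^1$ to a point. For $H=G,T$ we therefore also get
$$e^0_H:\cD^0_H:=\cD_H\otimes_{\cD_Z}\cB_Z\to\RG(BL^0H).$$
\end{construction}

By the topological Eilenberg--Moore theorem, $\cD_H$ is the cochain algebra of $\Map(S^1,BH(\CC))$. Similarly, $\cD_H^0=\cB_H\otimes_{\cB_H\otimes_{\cB_Z}\cB_H}\cB_H$ is the cochain algebra of the fiberwise free loop space of $BH(\CC)\to BZ(\CC)$. This space classifies the group of loops in $H(\CC)$ with constant image in $Z(\CC)$.

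The slant product with the class of $S^1$ is a natural derivation $d:P_H\to H^\bullet(\cD_H)$ of degree $-1$. For a smooth $\Lambda$-algebra $P$, let $\Omega_P$ be its algebra of differential forms.

\begin{lemma}\label{lemma: torus}
We have $H^\bullet(\cD_T)=\Omega_{P_T}$, and the maps $e_T$ and $e_T^0$ are isomorphisms.
\end{lemma}
\begin{proof}
The map $T\to Z$ has connected kernel, so it splits over $\breve\cO$. By the K\"unneth formula it suffices to consider $e_{\mathbb G_m}$. We have $H^\bullet(\cD_{\mathbb G_m})=\Lambda[x]\otimes\ext[dx]$, where $x$ is the first Chern class. On the other side, $L\mathbb G_m=L^+\mathbb G_m\times\varpi^\Z$, and $x$ restricts to a polynomial generator on $BL^+\mathbb G_m$. On $B\Z\times\Spec\breve K$, the universal line bundle is the trivial one with $\Z$ acting through $\varpi$. Up to sign, its Chern class is the product of a generator of $H^1(B\Z)$ with the Kummer class of $\varpi$. So $dx$ maps to a generator of $H^1(B\Z)$.
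\end{proof}

\subsection{Comparison with the free loop space}

\begin{proposition}\label{proposition: loop}
For every $\ell\neq p$, the map $e_G^0:\cD^0_G\to\RG(BL^0G)$ is an isomorphism.
\end{proposition}
\begin{proof}
Assume first that no root vanishes in $X^*(T)\otimes\Lambda$. Consider the commutative square
\begin{center}
\begin{tikzcd}
\cB_G\otimes_{\cD^0_G}\cB_T \arrow{r}{\alpha} \arrow{d} & \cB_G\otimes_{\RG(BL^0G)}\cB_T \arrow{d} \\
\cB_T\otimes_{\cD^0_T}\cB_T \arrow{r}{\cong} & \cB_T\otimes_{\RG(BL^0T)}\cB_T.
\end{tikzcd}
\end{center}
The bottom map is an isomorphism by Lemma \ref{lemma: torus}. By Lemma \ref{lemma: EM}, the upper right corner computes the $L^+T$-equivariant cohomology of $\Gr^0$. By the topological Eilenberg--Moore theorem, the upper left corner computes the torus-equivariant cohomology of the based loop space of $G_\der(\CC)$. By Quillen's theorem \cite{Mit88}, this is the equivariant cohomology of the complex affine Grassmannian of $G_\der$. The two Grassmannians have the same numbers of cells in each dimension. So the source and target of $\alpha$ have the same finite Betti numbers.

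On the complex Grassmannian, restriction to the torus fixed points is injective in equivariant cohomology. Indeed, the weights of the torus on each cell are roots, so the Euler class of each cell is nonzero in the domain $P_T$, and one argues by induction on the cells. The fixed points are loops in $T(\CC)$, so this restriction factors through the left vertical map. Hence that map is injective on cohomology. Therefore $\alpha$ is injective on cohomology, and so it is an isomorphism.

Tensoring over $\cB_T$ with $\Lambda$, we see that
$$\beta:\cB_G\otimes_{\cD^0_G}\Lambda\to\cB_G\otimes_{\RG(BL^0G)}\Lambda=\RG(\Gr^0)$$
is an isomorphism. This holds without the assumption on roots. To see it, embed $G_{\breve\cO}$ into a split group with the same derived group and with a torus as center. The roots of the larger group are primitive characters. The map $\beta$ is functorial, and the embedding changes neither its source nor its target.

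Finally, tensor $\beta$ over $\cB_G$ with $\Lambda$ and apply Lemma \ref{lemma: Zeeman}. Its hypothesis holds because $L^0G$ and its topological counterpart are connected.
\end{proof}

\subsection{Explicit generators}

The following conditions make sense without the assumption on $G_\der$.

\begin{setup}\label{setup}
Let $G$ be unramified. We assume that $\ell\neq p$ satisfies:
\begin{itemize}
\item[(i)] $H^\bullet(G(\CC),\Z)$ has no $\ell$-torsion;
\item[(ii)] $\ell$ does not divide the degree of the splitting field of $G$;
\item[(iii)] $W$ acts faithfully on $X^*(T)\otimes\Lambda$, which is automatic for odd $\ell$.
\end{itemize}
\end{setup}

Condition (i) holds for $G$ if and only if it holds for the simply connected cover of $G_\der$ and $\pi_1(G)$ has no $\ell$-torsion. It implies that $P_G=\Lambda[x_1,\dots,x_r]$ with $\deg x_i=2d_i$, and that $P_T$ is free of rank $|W|$ over $P_G\subseteq P_T^W$ \cite{Bor61}. By (iii), the extension of fraction fields is Galois. So the Jacobian determinant $\Delta\in P_T$ of the $x_i$ is nonzero, and $\Omega_{P_G}\to\Omega_{P_T}$ is injective.

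The Frobenius endomorphism of $T_k$ acts on $X^*(T)$ as $q\gamma$, where $\gamma$ has finite order prime to $\ell$ by (ii). We may thus choose the $x_i$ with $\gamma x_i=\varepsilon_ix_i$. This defines the $\varepsilon_i$ in \eqref{equation: I and J}.

\begin{corollary}\label{corollary: BLG}
Assume Setup \ref{setup}, with $G_\der$ simply connected, and put $y_i=dx_i$. Restriction to $BLT$ identifies $H^\bullet(BLG)$ with
$$\Omega_{P_G}=\Lambda[x_1,\dots,x_r]\otimes\ext[y_1,\dots,y_r],$$
and $H^\bullet(BL^0G)$ is its quotient by the $y_i$ with $d_i=1$. The endomorphism $\sigma$ of $LG$ acts by
$$\sigma x_i=\varepsilon_iq^{d_i}x_i,\qquad\sigma y_i=\varepsilon_iq^{d_i-1}y_i.$$
\end{corollary}
\begin{proof}
The image of $H^\bullet(\cD_G)\to H^\bullet(\cD_T)=\Omega_{P_T}$ contains $\Omega_{P_G}$. By Lemma \ref{lemma: Tor}, the Betti numbers of $\cD_G$ are at most those of $\Omega_{P_G}$. So $H^\bullet(\cD_G)=\Omega_{P_G}$. This is free over $H^\bullet(\cD_Z)$, which is generated by the $x_i,y_i$ with $d_i=1$. Together with Proposition \ref{proposition: loop}, this describes $H^\bullet(BL^0G)$.

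In particular, $H^\bullet(BLG)\to H^\bullet(BL^0G)$ is surjective. By the Leray--Hirsch theorem for the $\pi$-cover $BL^0G\to BLG$, lifts of a basis of $H^\bullet(BL^0G)$ form a basis of $H^\bullet(BLG)$ over $H^\bullet(B\pi)=\ext[y_i\mid d_i=1]$. Hence $e_G$ is an isomorphism.

The action of $\sigma$ can be read off on $LT=L^+T\times X_*(T)$. It is $q\gamma$ on $H^2(BL^+T)=X^*(T)\otimes\Lambda$, and $\gamma$ on $H^1(BX_*(T))=X^*(T)\otimes\Lambda$. So $\sigma\circ d=q^{-1}d\circ\sigma$ on $P_T$.
\end{proof}

\section{The cohomology of \texorpdfstring{$\Bun_G$}{Bun G}}\label{section: main}

\subsection{The product formula}

Let $\tau$ be a generator of tame inertia and $\Phi$ a geometric Frobenius element, so that $\Phi^{-1}\tau\Phi=\tau^q$. They generate the group $\Gamma=\tau^{\Z[1/p]}\rtimes\Phi^\Z$. It acts on $\RG(BG_{K^s})\cong\cB_G$ through its quotient $\Phi^\Z$.

\begin{theorem}\label{theorem: product formula}
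Let $G$ be unramified, semisimple and simply connected, and let $\ell\neq p$. Then $\RG(\Bun_G)\cong\colim_{B\Gamma}\cB_G$ as $E_\infty$-algebras.
\end{theorem}
\begin{proof}
Here $L^0G=LG$. Proposition \ref{proposition: comparison} and Lemma \ref{lemma: Lang square} give $\RG(\Bun_G)\cong\RG(BLG)_\sigma$.

The endomorphism $\sigma$ of $BLG$ pulls torsors back along the automorphism $\sigma$ of $\Spec\WW(A)[1/\varpi]$. In the decomposition of Lemma \ref{lemma: generic fibers}(2), this automorphism acts on $\RG(\breve K)$ by $\Phi^{-1}$. On $\RG(A)$ it acts by the absolute Frobenius, which is canonically the identity. It follows that \eqref{equation: evaluation} intertwines $\Phi$ on $\cB_G$ with $\sigma\otimes\Phi$ on $\RG(BLG)\otimes\RG(\breve K)$.

Restriction to $\tau^{\Z[1/p]}$ identifies $\RG(\breve K)$ with the cochains of $B\Z[1/p]$, compatibly with $\Phi$. By adjunction we get a map
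$$\cB_G\otimes B\Z[1/p]\to\RG(BLG)$$
which intertwines $\Phi$ and $\sigma$. It is the filtered colimit of the maps $e_G$ attached to the generators $\tau^{1/p^n}$. So it is an isomorphism by Proposition \ref{proposition: loop}. Its source is the colimit of $\cB_G$ over $B\Z[1/p]$. Taking the coequalizer of $\id$ and $\Phi$ on it gives the colimit over $B\Gamma$.
\end{proof}

\subsection{Degeneration of the spectral sequence}

\begin{proposition}\label{proposition: degeneration}
Assume Setup \ref{setup}, with $G_\der$ simply connected. Then the bar spectral sequence of $(\RG(BLG),\sigma)$ degenerates.
\end{proposition}
\begin{proof}
We use the two observations of \S\ref{subsection: coinvariants}.

\emph{Step 1: tori.} The decomposition $LT=L^+T\times X_*(T)$ is $\sigma$-equivariant. By multiplicativity we may treat the two factors separately. For $BL^+T$, the initial page is generated in $\Tor$-degrees $0$ and $1$ by Lemma \ref{lemma: Tor}, so there are no differentials.

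For $BX_*(T)$, condition (ii) shows that $H^1(BX_*(T))\to H^1(BX_*(T)^\sigma)$ is the projection to the eigenspace of eigenvalue $1$. By Lemma \ref{lemma: Tor}, restriction to $X_*(T)^\sigma$ is an isomorphism on initial pages. This reduces us to $\Z$ with the trivial action, that is, to the spectral sequence computing the Hochschild homology of the cochains of $S^1$. These cochains are formal as an associative algebra, so the spectral sequence degenerates.

\emph{Step 2: the case where $\Delta$ does not vanish identically on $(\Spec P_T)^\sigma$.} By Step 1 and Corollary \ref{corollary: BLG}, it suffices to prove that $E(\Omega_{P_G},\sigma)\to E(\Omega_{P_T},\sigma)$ is injective. Put $P=P_G$ and $Q=P_T[1/\Delta]$. As $\Delta$ is an eigenvector, $\sigma$ acts on $Q$. The map $P\to Q$ is \'etale, so $\Omega_Q=\Omega_P\otimes_PQ$. Let $P_0$ and $Q_0$ be the coordinate rings of the fixed point schemes of $\sigma$ on $\Spec P$ and $\Spec Q$.

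Apply flat base change for $\Tor$ along $P\otimes P\to Q\otimes Q$. The diagonal of $\Spec Q$ is open and closed in the preimage of the diagonal of $\Spec P$, and the same holds for the graphs of $\sigma$. Hence $Q_0$ is \'etale over $P_0$, and
$$E(\Omega_Q,\sigma)=E(\Omega_P,\sigma)\otimes_{P_0}Q_0.$$
The ring $P_0=\Lambda[x_i\mid i\in I]$ is a domain and $Q_0\neq0$ by assumption, so $P_0\to Q_0$ is injective. By Lemma \ref{lemma: Tor}, $E(\Omega_P,\sigma)$ is free over $P_0$. So it injects into $E(\Omega_Q,\sigma)$, and this map factors through $E(\Omega_{P_T},\sigma)$.

\emph{Step 3: the general case.} Choose $n$ prime to $\ell$ with $\gamma^n=1$ and $q^n\equiv1\pmod\ell$. Let $K_n/K$ be the unramified extension of degree $n$ and put $G'=\Res_{K_n/K}G_{K_n}$. This group satisfies Setup \ref{setup}. We have $LG'=(LG)^n$, and its Frobenius is $\sigma$ on each factor followed by a cyclic shift. Since $\sigma^n=1$ on $P_T$, the fixed points on $(\Spec P_T)^n$ are the tuples $(v,\sigma v,\dots,\sigma^{n-1}v)$ with $v$ arbitrary. The Jacobian of $G'$ is nonzero at such a tuple when $\Delta(v)\neq0$. So Step 2 applies to $G'$.

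The diagonal $G\to G'$ induces the multiplication map $\Omega_{P_G}^{\otimes n}\to\Omega_{P_G}$. Let superscripts denote the tensor factors. Then
$$x_i\mapsto\frac1n\sum_{m=1}^nx_i^{(m)},\qquad y_i\mapsto\frac1n\sum_{m=1}^ny_i^{(m)}$$
defines a $\sigma$-equivariant algebra section of this map. So $\RG(BLG')\to\RG(BLG)$ is surjective on initial pages, and degeneration for $G'$ implies degeneration for $G$.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{theorem: main}
Assume Setup \ref{setup}, and define $I$ and $J$ by \eqref{equation: I and J}.
\begin{itemize}
\item[(1)] The cohomology of each connected component of $\Bun_G$ has Poincar\'e series \eqref{equation: series}.
\item[(2)] If $G$ is semisimple and simply connected, the ring $H^\bullet(\Bun_G)$ has an increasing multiplicative filtration with associated graded ring
$$\bigotimes_{i\in I}\bigl(\Lambda[x_i]\otimes\ext[\xi_i]\bigr)\otimes\bigotimes_{j\in J}\bigl(\ext[y_j]\otimes\Lambda\langle\eta_j\rangle\bigr),$$
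where $x_i,\xi_i,y_j,\eta_j$ have degrees $2d_i,\ 2d_i-1,\ 2d_j-1,\ 2d_j-2$.
\end{itemize}
\end{theorem}
\begin{proof}
Assume first that $G_\der$ is simply connected. After sheafification, $LG/_\sigma LG$ is the disjoint union of substacks $Y_\kappa$ indexed by $\kappa\in\pi/(1-\sigma)\pi$. Choose $b\in G(\breve K)$ mapping to $\kappa$ and put $\sigma_b=\mathrm{Ad}(b)\circ\sigma$. Then $Y_\kappa$ is the quotient of $L^0G\cdot b$ by the preimage of $\pi^\sigma$ in $LG$. So $g\mapsto gb$ defines a $\pi^\sigma$-cover
$$\widetilde Y_\kappa=L^0G/_{\sigma_b}L^0G\to Y_\kappa.$$
By Lemma \ref{lemma: Lang square}, $\RG(\widetilde Y_\kappa)=\RG(BL^0G)_{\sigma_b}$. The element $b$ makes the map $BL^0G\to BLG$ equivariant for $\sigma_b$ and $\sigma$. The induced map of coequalizers factors as
$$\RG(BLG)_\sigma\to\RG(Y_\kappa)\to\RG(\widetilde Y_\kappa).$$

By Corollary \ref{corollary: BLG}, $H^\bullet(BLG)\to H^\bullet(BL^0G)$ has an equivariant algebra section. So the composite is surjective on initial pages. By Proposition \ref{proposition: degeneration}, the spectral sequence for $\widetilde Y_\kappa$ degenerates, and $H^\bullet(Y_\kappa)\to H^\bullet(\widetilde Y_\kappa)$ is surjective.

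By Lemma \ref{lemma: Tor}, the associated graded ring of $H^\bullet(\widetilde Y_\kappa)$ is the ring in (2), with the factors for $j\in J$ with $d_j=1$ omitted. The number of omitted factors is the rank of the lattice $\pi^\sigma$, by (ii). By Leray--Hirsch, $H^\bullet(Y_\kappa)\cong H^\bullet(B\pi^\sigma)\otimes H^\bullet(\widetilde Y_\kappa)$, and this has Poincar\'e series \eqref{equation: series}. In particular $H^0(Y_\kappa)=\Lambda$.

Proposition \ref{proposition: comparison} gives a ring isomorphism $H^\bullet(\Bun_G)\cong\prod_\kappa H^\bullet(Y_\kappa)$. The connected components of $\Bun_G$ are open \cite[Corollary IV.1.23]{FS21}, so they correspond to the primitive idempotents of this ring. This proves (1) when $G_\der$ is simply connected. When $\pi=0$, it also proves (2).

For general $G$, choose a central extension $1\to Z'\to\widetilde G\to G\to1$ in which $Z'$ is an induced torus and $\widetilde G_\der$ is simply connected, both split by the splitting field of $G$. Then $\widetilde G$ and $Z'$ satisfy Setup \ref{setup}. The injection $X_*(Z')\to\pi_1(\widetilde G)$ has cokernel $\pi_1(G)$. By (i) and (ii), it has an equivariant retraction over $\Z_{(\ell)}$. Clearing denominators, we get a homomorphism $\chi:\widetilde G\to Z'$ whose restriction to $Z'$ is the $m$-th power map, with $m$ prime to $\ell$.

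The map $\Bun_{\widetilde G}\to\Bun_G$ is a $\Bun_{Z'}$-torsor \cite[Lemma III.2.10]{FS21}. The coinvariants of $X_*(Z')$ are torsion free, so they inject into those of $\pi_1(\widetilde G)$. Hence each component of $\Bun_{\widetilde G}$ is a $Z'(K)$-gerbe over a component of $\Bun_G$, and every component of $\Bun_G$ occurs. The $m$-th power map is an isomorphism on $H^\bullet(Z'(K),\Lambda)$. So classes pulled back along $\chi$ restrict to a basis of the cohomology of each fiber. By Leray--Hirsch, the Poincar\'e series for $\widetilde G$ is the product of those for $G$ and $Z'$. The expression \eqref{equation: series} satisfies the same relation, because $\widetilde G\to G\times Z'$ is an isogeny of degree prime to $\ell$. This proves (1) for $G$.
\end{proof}

\subsection{Cohomology of \texorpdfstring{$p$}{p}-adic groups}

For $b\in G(\breve K)$, let $G_b(K)$ be its $\sigma$-centralizer and $\nu_b$ its dominant Newton point. From now on $2\rho$ denotes the sum of the positive roots.

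\begin{corollary}\label{corollary: group cohomology}
Let $\ell\neq p$, let $b$ be basic, and let $Y$ be the component of $\Bun_G$ containing $b$. Let $c$ be the infimum of $\langle2\rho,\nu_{b'}\rangle$ over the non-basic $b'$ in $Y$. Then the restriction $H^i(Y)\to H^i(G_b(K),\Lambda)$ is bijective for $i\leq2c-2$ and injective for $i=2c-1$.

If $G$ is split, almost simple and simply connected of rank $r$, then $Y=\Bun_G$, $G_b(K)\cong G(K)$ and $c\geq r+1$.
\end{corollary}
\begin{proof}
The basic stratum is open in $Y$, and its cohomology is $H^\bullet(G_b(K),\Lambda)$ \cite[Theorems III.4.5, V.1.1]{FS21}. The stack $\Bun_G$ is cohomologically smooth of dimension $0$, and the stratum of $b'$ is cohomologically smooth of dimension $-\langle2\rho,\nu_{b'}\rangle$ \cite[IV.1.19, IV.1.22]{FS21}. So the $!$-restriction of $\Lambda$ to that stratum lies in degree $2\langle2\rho,\nu_{b'}\rangle$. Exhausting $Y$ by open substacks with finitely many strata, we see that cohomology with supports in the non-basic locus vanishes below degree $2c$. This proves the first claim.

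For the second, let $b'$ be non-basic, and choose a simple root $\alpha$ with $\langle\alpha,\nu_{b'}\rangle>0$. The class of $b'$ comes from a basic element of the centralizer of $\nu_{b'}$, and the fundamental weight $\omega_\alpha$ is a character of this centralizer. So $\langle\omega_\alpha,\nu_{b'}\rangle$ is an integer. It is positive, since $\nu_{b'}$ is dominant and nonzero.

Let $M$ be the maximal standard Levi subgroup omitting $\alpha$. Then $2\rho-2\rho_M=m\omega_\alpha$ with $m=2-\langle2\rho_M,\alpha^\vee\rangle$, so $\langle2\rho,\nu_{b'}\rangle\geq m$. All positive roots of $M$ pair non-positively with $\alpha^\vee$. For each simple root $\beta\neq\alpha$, sum the simple roots other than $\alpha$ on the path from $\beta$ to $\alpha$ in the Dynkin diagram. This gives $r-1$ distinct positive roots of $M$ which pair negatively with $\alpha^\vee$. Hence $m\geq r+1$.
\end{proof}

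We finish with two examples which compare Theorem \ref{theorem: main} with the stratification.

\begin{example}\label{example: SL2}
Let $G=SL_2$, with $\ell$ odd and $q\equiv-1\pmod\ell$. Then \eqref{equation: series} equals $(1+t^3)/(1-t^4)$, so $H^3(\Bun_G)$ is one-dimensional. The action on the Bruhat--Tits tree shows that $H^3(SL_2(K),\Lambda)$ is two-dimensional, with one class from each type of vertex. So the range $i\leq2r$ cannot be enlarged in general, and the spectral sequence of the Harder--Narasimhan stratification need not degenerate.
\end{example}

\begin{example}\label{example: Sp4}
Let $G=Sp_4$, with $q$ of order $3$ modulo $\ell$. The degrees are $2$ and $4$. The set $I$ is empty and $J$ contains only the index of degree $4$. So \eqref{equation: series} equals
$$\frac{1+t^7}{1-t^6}=1+\sum_{a\geq1}\bigl(t^{6a}+t^{6a+1}\bigr).$$
Here the answer can be confirmed on the strata. By \cite{HI24}, a stratum contributes the cohomology of $G_{b'}(K)$ twisted by a modulus character. For the Borel and Klingen strata, this character is nontrivial on the center, so they contribute nothing. For the Siegel strata it is the cube of the absolute value of the determinant or reduced norm, which is trivial modulo $\ell$. These strata have codimension $3a$ for $a\geq1$, and each contributes one class in degree $6a$ and one in degree $6a+1$.
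\end{example}

\end{document}
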